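# The space of Zoll Finsler two-spheres is contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of Zoll Finsler metrics on the two-sphere, reversible or not, deformation retracts onto the space of round metrics, equivariantly under all diffeomorphisms. In particular it is contractible. The proof applies curve shortening to the dual curves in the space of geodesics, which for a Riemannian metric are the boundaries of the twistor disks. Using optimal transport, we also show that every Zoll Riemannian metric produced by the global twistor construction of LeBrun and Mason can be deformed to a round metric through Zoll Riemannian metrics.

## 1. Introduction

A *Finsler metric* is a function $F:TM\to[0,\infty)$ that is positively homogeneous of degree one, and smooth and positive off the zero section, with $F^2$ having positive definite fibrewise Hessian. It is *reversible* if it equals its reverse $\check F(v)=F(-v)$. Following [LM02, Sa], a metric is *Zoll* if all its geodesics are simple closed curves of the same length.

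Whether the space of Zoll Riemannian metrics on $S^2$ is connected is a well-known open problem [Be, Question 200]. Sabourau [Sa] posed the same question for Finsler metrics. The following was known.

* Zoll's surfaces of revolution and Guillemin's metrics [Gu] come with deformations to the round metric.
* LeBrun and Mason [LM02] described the Zoll Riemannian metrics near the round one by holomorphic disks in $\mathbb{CP}^2$. The deformation theory of such disks is developed in [Le]. In [LM10] the construction was extended to the non-perturbative class of *docile* boundary conditions. These form a connected space, but the isotopies given there produce only projective structures, not metrics.
* The Ricci flow does not preserve the Zoll condition [Ja].
* The geodesic flow of a Zoll sphere is conjugate to that of the round sphere [ABHS]. The conjugacy need not preserve the fibres of the tangent bundle, so it gives no path of metrics.
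* Sabourau [Sa], using curve shortening as in Hsu [Hs], proved that the space of *reversible* Zoll Finsler metrics on $\mathbb{RP}^2$ is contractible. His method needs every geodesic to bisect the area of a fixed round sphere, which antipodal symmetry guarantees. He left open both the case of $S^2$ and the non-reversible case.

We settle both cases. Let $M$ be the smooth two-sphere. Let $\mathcal Z$ be the space of Zoll Finsler metrics on $M$ with geodesics of length $2\pi$, and let $\mathcal R\subset\mathcal Z$ be the Riemannian metrics of curvature $1$. All spaces carry the $C^\infty$ topology.

**Theorem A.** *There is a strong deformation retraction $R_\tau:\mathcal Z\to\mathcal Z$, $0\le\tau\le1$, of $\mathcal Z$ onto $\mathcal R$. It commutes with every diffeomorphism of $M$ and with the reversal $F\mapsto\check F$. Each path $\tau\mapsto R_\tau(F)$ is smooth.*

**Corollary.** *The following statements hold both for all Finsler metrics and for reversible ones.*

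1. *The space of Zoll metrics on $S^2$ is contractible, and so is its quotient by the diffeomorphism group.*
2. *For any smooth action of a compact Lie group on $S^2$, the space of invariant Zoll metrics is contractible.*
3. *The space of Zoll metrics on $\mathbb{RP}^2$ is contractible.*

In particular, every Zoll Riemannian metric on $S^2$ can be deformed to a round one through reversible Zoll Finsler metrics. Our second result keeps the deformation Riemannian on the whole class constructed in [LM10]. Its terminology is recalled in Section 6.

**Theorem B.** *The space of Lagrangian docile surfaces in $\mathbb{CP}^2$ is contractible. The Zoll Riemannian metric of any such surface is joined to a round metric by a smooth path of Zoll Riemannian metrics.*

We do not settle the Riemannian question for non-docile metrics, since the paths of Theorem A need not stay Riemannian.

**Idea of the proof of Theorem A.** The oriented geodesics through $x\in M$ form a curve $C_x$ in the space $N$ of oriented geodesics. For a Riemannian metric, $C_x$ double covers the boundary of the twistor disk of $x$. Geodesics need not bisect the area of $M$, but the curves $C_x$ always bisect the symplectic area of $N$. We give $N$ a round metric with this area form and shorten all the $C_x$ at once.

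It then remains to recover a metric from the evolving family. Sturm's theorem gives its convexity. Its positivity, which is the extra difficulty in the non-reversible case, comes from normalizing a primitive at $t=\infty$.

The use of Sturm's theorem on families of shortening curves is taken from [Hs, Sa]. For the recovery of reversible metrics from an area form on $N$, see [AB].

## 2. The dual curves

Let $\mathbb S\subset\mathbb R^3$ be the unit sphere, with area form $\omega$. Let $\pi:Y\to M$ be the circle bundle of rays in $TM$, so that $Y\cong\mathbb{RP}^3$. Let $\iota:Y\to Y$ be the reversal of rays.

### 2.1 Finsler metrics as one-forms

A one-form $\alpha$ on $Y$ is *semibasic* if it vanishes on $\ker d\pi$. Such a form is the same thing as a fibre-preserving map $\Gamma:Y\to T^*M$, and $\alpha$ is the pullback of the Liouville form by $\Gamma$. For $v\in T_xM$ define
$$h_v:Y_x\to\mathbb R,\qquad h_v(\xi)=\Gamma(\xi)(v).$$

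A Finsler metric $F$ has a semibasic Hilbert form $\alpha_F$, whose map $\Gamma$ is the Legendre transform onto the unit cotangent bundle. It is a contact form, and its Reeb flow is the unit speed geodesic flow. For every $v\ne0$ it satisfies:

**(a)** $h_v$ has exactly two critical points, both nondegenerate;

**(b)** $\max h_v>0$.

**Lemma 1.** *Suppose that a semibasic form $\alpha$ satisfies (a) and (b) for all $v\neq0$. Then $F(v)=\max h_v$ is a Finsler metric, depending smoothly on $\alpha$, and $\Gamma$ is a diffeomorphism onto its unit cotangent bundle. In particular $\alpha$ is a contact form, and its Reeb orbits project to the unit speed geodesics of $F$.*

*Proof.* Along the plane curve $\Gamma|_{Y_x}$, the derivatives $\Gamma'$ and $\Gamma''$ are linearly independent. Otherwise some $v\ne0$ would annihilate both, contradicting (a).

So the curve is immersed and has nowhere vanishing curvature. By (a), each unoriented tangent direction occurs exactly twice, so the turning number is $\pm1$. The curve is therefore embedded and convex. By (b) it encloses the origin.

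Its support function $F|_{T_xM}$ is thus a Minkowski norm with this curve as unit co-circle. Smooth dependence follows because $h_v$ attains its maximum at a unique, nondegenerate point. ∎

### 2.2 A round metric with prescribed area

**Lemma 2.** *Let $g$ be a Riemannian metric on a two-sphere $\Sigma$, and let $\mu$ be a smooth positive density of mass $4\pi$. One can assign to them a metric $r(g,\mu)$ of curvature $1$ with area density $\mu$. The assignment is continuous and commutes with all diffeomorphisms. If $g$ has curvature $1$ and density $\mu$, then $r(g,\mu)=g$.*

*Proof.* Choose a conformal diffeomorphism $u:\Sigma\to\mathbb S$ with $\int u\,\mu=0$. By uniformization and the conformal barycentre theorem [DE], it exists and is unique up to $O(3)$. Let $g_1$ be the pullback of the round metric by $u$, and let $\mu_1$ be its density. Normalized uniformizing maps depend continuously on $g$ in the $C^\infty$ topology [ES], and the barycentre depends continuously on the measure. Hence $g_1$ depends continuously on $(g,\mu)$.

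Now apply Moser's argument. Solve $(\Delta_{g_1}\psi)\mu_1=\mu_1-\mu$, and put $\mu^\lambda=(1-\lambda)\mu_1+\lambda\mu$. The flow $\Phi_\lambda$ of the vector field $(\mu_1/\mu^\lambda)\nabla^{g_1}\psi$ satisfies $\Phi_\lambda^*\mu^\lambda=\mu_1$. Set $r(g,\mu)=(\Phi_1)_*g_1$. ∎

### 2.3 The dual curves bisect

Call a smooth map $c:Y\to\mathbb S$ a *bisecting family* if it embeds every fibre $Y_x$ as a curve dividing $\mathbb S$ into two regions of area $2\pi$.

**Proposition 3.** *Every $F\in\mathcal Z$ determines, up to composition with an element of $SO(3)$, a bisecting family $c^F$ such that*
$$(c^F)^*\omega=d\alpha_F .$$
*Locally on $\mathcal Z$, the family $c^F$ can be chosen to depend continuously on $F$. For $\phi\in\operatorname{Diff}(M)$ we have, up to $SO(3)$,*
$$c^{\phi^*F}=c^F\circ\phi_*,\qquad c^{\check F}=-c^F\circ\iota. \tag{1}$$

*Proof.* The geodesic flow is a free action of $\mathbb R/2\pi\mathbb Z$ on $Y$. Let $\nu:Y\to N$ be the quotient. Then $\alpha_F$ is a connection form, and $d\alpha_F=\nu^*\omega_N$ for an area form $\omega_N$.

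The oriented closed surface $N$ has finite fundamental group, so it is a sphere. Since $H_1(Y)=\mathbb Z/2$, the Euler number of $\nu$ is $\pm2$. Therefore $\int_N\omega_N=4\pi$.

The restriction $\nu|_{Y_x}$ is an immersion, because the geodesic vector field is nowhere vertical. It is injective, because geodesics are simple. So $C_x=\nu(Y_x)$ bounds a disk $D\subset N$. The circle $Y_x$ is a *closed horizontal* lift of $C_x$, so the holonomy around $C_x$ is trivial. This means $\int_D\omega_N\in2\pi\mathbb Z$. As this area lies strictly between $0$ and $4\pi$, it equals $2\pi$.

Next we give $N$ an auxiliary metric. Averaging $p(v)^2$ over the unit ball of $F|_{T_xM}$ defines an inner product on covectors $p$. This gives a Riemannian metric on $M$, and hence a Sasaki metric on $Y$. For $\zeta\in T_y^*N$, set
$$|\zeta|^2=\int_{\nu^{-1}(y)}|\nu^*\zeta|^2\,|\alpha_F| .$$

Apply Lemma 2 to this metric and the density $|\omega_N|$. Choose an orientation-preserving isometry from the resulting round sphere to $\mathbb S$, and let $c^F$ be its composition with $\nu$.

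Every step commutes with diffeomorphisms of $M$. Also $\alpha_{\check F}=-\iota^*\alpha_F$, and $\iota$ preserves the Sasaki metric, which is the same for $F$ and $\check F$. This proves (1).

For continuity, fix $F_*$. For $F$ near $F_*$, average $c^{F_*}:Y\to\mathbb R^3$ over the $F$-orbits and project radially to $\mathbb S$. The resulting map is close to $c^{F_*}$ and constant on $F$-orbits, so it is a submersion whose fibres are those orbits. It identifies $N$ with a fixed sphere, continuously in $F$. Under this identification all the data above are continuous in $F$. Fixing a point and a tangent direction then makes the choice of isometry continuous. ∎

## 3. Shortening a bisecting family

For an oriented curve $c$ in $\mathbb S$, write $s$ for arclength, and put
$$T=c_s,\qquad n=c\times T,\qquad k=\langle T_s,n\rangle .$$
The curve shortening flow is $\partial_tc=kn$.

We use its standard properties: short-time existence, uniqueness, preservation of embeddedness, and smooth dependence on initial data over compact time intervals. We also use the following theorem.

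> **Grayson's theorem** [Gr]. An embedded closed curve on a closed surface either shrinks to a point in finite time, or flows for all time with curvature tending to zero in $C^\infty$.

Convergence of a single bisecting curve to a great circle is due to Gage [Ga] and Grayson; see [Hs, Sa] for families. We prove the precise version that we need.

**Proposition 4.** *Let $c$ be a bisecting family, and let $c_t$ be obtained by applying the flow on each fibre.*

1. *The map $c_t$ is a bisecting family for all $t\ge0$. It converges to a smooth map $c_\infty$ taking each fibre diffeomorphically onto a great circle.*
2. *For each $r$, the derivatives of $c_t-c_\infty$ on $Y\times[0,\infty)$ of order at most $r$ are bounded by $C_re^{-t}$. The constant $C_r$ is uniform on some neighbourhood of $c$ among bisecting families.*

*Consequently $(c,t)\mapsto c_t$ is continuous for $t\in[0,\infty]$.*

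*Proof.* **Step 1: a single curve.** Let $A(t)$ be the area of the region into which $n$ points. By Gauss–Bonnet,
$$A'=-\oint k\,ds=A-2\pi. \tag{2}$$
So a bisecting curve remains bisecting, and cannot shrink to a point. By Grayson's theorem it flows for all time, and $k\to0$ in $C^\infty$.

Its length is nonincreasing and at least $2\pi$. Along a sequence of times, it therefore converges smoothly to a great circle traversed $j\geq1$ times. Nearby curves are graphs of $2\pi j$-periodic functions $f$. The function $f(\cdot+2\pi)-f$ has mean zero, so it vanishes somewhere. Embeddedness therefore forces $j=1$.

**Step 2: curves near the equator.** Write such a curve as
$$\gamma_f(\varphi)=\frac{(\cos\varphi,\sin\varphi,f(\varphi))}{\sqrt{1+f(\varphi)^2}} .$$
Great circles correspond to $f\in E:=\operatorname{span}(\cos,\sin)$. Up to reparametrization, the flow is
$$f_t=B(f,f')(f''+f),\qquad B=\frac{(1+f^2)^2}{1+f^2+f'^2}. \tag{3}$$

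Fix $m\ge5$. Let $H^m$ be the Sobolev space on the circle, and let $\operatorname{pr}:H^m\to H^m_0$ subtract the mean. Define Hilbert spaces
$$\mathcal X=e^{-t}\big(L^2(\mathbb R_+,H^{m+1})\cap H^1(\mathbb R_+,H^{m-1})\big),\qquad \mathcal Y=e^{-t}L^2(\mathbb R_+,H^{m-1}).$$
Then $\mathcal X$ embeds continuously in $e^{-t}C_b([0,\infty),H^m)$. Writing $f=\ell+\eta$, define
$$\Psi:E\times\mathcal X\to\mathcal Y\times H_0^m,\qquad
\Psi(\ell,\eta)=\big(\eta_t-B(f,f')(\eta''+\eta),\ \operatorname{pr}f(0)\big).$$
This map is smooth near $0$, because $C_b([0,\infty),H^{m-1})$ is a Banach algebra acting on $\mathcal Y$. Its derivative at $0$ is
$$(\ell,\eta)\mapsto\big(\eta_t-\eta''-\eta,\ \ell+\operatorname{pr}\eta(0)\big).$$

This derivative is an isomorphism. Indeed, on the $j$-th Fourier coefficient of $e^t\eta$, its first component acts as $\partial_t+j^2-2$.

* For $|j|\ge2$, solve forward from the prescribed initial value. The usual energy estimate gives the bound in $\mathcal X$.
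* For $|j|\le1$, there is a unique square-integrable solution, obtained by integrating from $t=\infty$. Then $\ell$ is determined by the prescribed first harmonics at $t=0$.

By the inverse function theorem, for each small $f_0\in H^m$ there is a solution $f=\ell+\eta$ of (3) with $\operatorname{pr}f(0)=\operatorname{pr}f_0$. The pair $(\ell,\eta)$ depends smoothly on $f_0$.

This solution converges to a great circle, so by (2) it bisects at all times. Adding a constant to $f$ changes the area strictly monotonically. Hence, if $f_0$ is bisecting, then $f(0)=f_0$, and $f$ is the flow of $f_0$.

**Step 3: families.** Fix $r$, take $m$ large compared with $r$, and fix $x_0\in M$. By Step 1 there is a time $t_0$ at which the curve over $x_0$, after a rotation, lies in the neighbourhood used in Step 2. The same then holds for all $x$ near $x_0$ and all families near $c$.

Step 2 bounds the $x$-derivatives of $\ell$, and of $\eta$ in $\mathcal X$, locally uniformly. By Sobolev embedding and (3), the derivatives of $\eta$ in $(x,\varphi,t)$ up to the required order are $O(e^{-t})$.

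The normally parametrized solution is $\gamma_f(\varphi)$, where $\varphi$ solves the ordinary differential equation
$$\dot\varphi=-\langle\partial_t\gamma_f,\partial_\varphi\gamma_f\rangle/|\partial_\varphi\gamma_f|^2 .$$
The right side and its derivatives are $O(e^{-t})$. By Gronwall's inequality, applied to this equation and its derivatives, its flow converges at rate $e^{-t}$ to a family of circle diffeomorphisms.

Finitely many neighbourhoods of points $x_0$ cover $M$. This proves (1) and (2) of the proposition. The last assertion follows from these locally uniform bounds and from continuity at finite times. ∎

## 4. Recovering the metrics

Fix $F\in\mathcal Z$ and let $c_t$ be the flow of $c^F$. Orient the fibres of $Y$. Regard $c,T,n,k$ as functions on $Y\times[0,\infty)$, and define there
$$\beta=\langle dT,n\rangle .$$
Expanding $dT$ and $dn$ in the frame $(c,T,n)$ gives
$$d\beta=-c^*\omega,\qquad\beta(\partial_s)=k,\qquad\beta(\partial_t)=k_s. \tag{4}$$
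We also have the usual identities
$$[\partial_t,\partial_s]=k^2\partial_s,\qquad k_t=k_{ss}+k^3+k. \tag{5}$$

### 4.1 The primitive normalized at infinity

A semibasic primitive of $c_t^*\omega$ is unique only up to the differential of a function on $M$. Condition (b) depends on this choice. The next lemma makes the choice we need.

**Lemma 5.** *There is a unique bounded smooth function $\theta$ on $Y\times[0,\infty)$ with*
$$\theta_s=k,\qquad\theta_t=k_s+\theta. \tag{6}$$
*It depends continuously on the initial family. It is $O(e^{-t})$ together with each of its derivatives, locally uniformly in that family.*

*Proof.* Since the curves bisect, $\oint k\,ds=0$ on each fibre. Let $\theta^0$ be the fibrewise primitive of $k$ with $\oint\theta^0ds=0$. By Proposition 4, $k$ and $\theta^0$ are $O(e^{-t})$ with all derivatives.

Put $b=\theta^0_t-k_s-\theta^0$. By (5),
$$b_s=(k_t-k^3)-k_{ss}-k=0 .$$
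So $b=b(x,t)$, and the function
$$\theta=\theta^0+\int_0^\infty e^{-\lambda}\,b(x,t+\lambda)\,d\lambda$$
solves (6). The decay and the continuity follow from this formula.

The difference of two solutions has the form $e^tg(x)$, which is bounded only if $g=0$. ∎

Define
$$\alpha=d\theta-\beta,$$
and let $\alpha_t$ be its restriction to $Y\times\{t\}$. By (4) and (6),
$$d\alpha=c^*\omega,\qquad\alpha(\partial_s)=0,\qquad\alpha(\partial_t)=\theta. \tag{7}$$
Thus $\alpha_t$ is semibasic. It converges exponentially, with all derivatives, to a form $\alpha_\infty$.

The form $\alpha_0-\alpha_F$ is closed and semibasic, and $H^1(Y;\mathbb R)=0$. Hence
$$\alpha_0=\alpha_F+\pi^*d\psi\qquad\text{for some }\psi\in C^\infty(M). \tag{8}$$

Now fix $0\ne v\in T_xM$. Let $h$ be the function on $Y_x\times[0,\infty]$ which at time $t$ is the function $h_v$ of $\alpha_t$. Put $w=h_s$.

**Lemma 6.** *For $t<\infty$,*
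$$h_t=h_{ss}+h,\qquad w_t=w_{ss}+(1+k^2)w. \tag{9}$$

*Proof.* Use bundle coordinates $(x^1,x^2,u)$ on $Y$. Extend $v$ as a constant combination of $\partial_{x^1}$ and $\partial_{x^2}$, so that it commutes with $\partial_u$ and $\partial_t$. Then $h=\alpha(v)$.

By (7),
$$h_s=d\alpha(\partial_s,v)=\omega(T,dc(v))=\langle dc(v),n\rangle .$$
So $dc(v)=aT+wn$ for some function $a$. Differentiating $T=c_u/|c_u|$ in the direction $v$ gives
$$\beta(v)=\langle(aT+wn)_s,n\rangle=ka+w_s .$$
Using (7) again, together with $d\theta=\alpha+\beta$, we find
$$h_t=d\alpha(\partial_t,v)+d\theta(v)=-ka+h+(ka+w_s)=h_{ss}+h .$$
The equation for $w$ follows by differentiating and using (5). ∎

### 4.2 Convexity and positivity at finite times

We use Sturm's theorem in the following form.

> **Sturm's theorem** [An]. Let $w$ be a nontrivial solution of a linear second-order parabolic equation with smooth coefficients on a circle. For $t>0$, the number of zeros of $w(\cdot,t)$ is finite and nonincreasing. It drops strictly across any time at which $w$ has a multiple zero.

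**Lemma 7.** *For $0\le t<\infty$, the form $\alpha_t$ satisfies (a) and (b).*

*Proof.* By (8), $w(\cdot,0)$ has exactly two zeros, both simple. The same holds for small $t>0$. By Sturm's theorem, $w(\cdot,t)$ never has more than two zeros.

On the other hand, $w=h_s$ always has at least two zeros. So the number of zeros never drops, and both zeros remain simple. This is (a).

Suppose that (b) fails, so that $h\le0$ at some time $t_0$. By (a), $h(\cdot,t_0)\not\equiv0$. The strong maximum principle gives $h\le-\delta<0$ at time $t_1=t_0+1$. Comparison in (9) then gives
$$h\le-\delta e^{t-t_1}\qquad(t\ge t_1).$$
This contradicts the convergence of $\alpha_t$. ∎

### 4.3 The limit does not degenerate

**Lemma 8.** *The function $w(\cdot,\infty)$ is not identically zero.*

*Proof.* We use the standard Dirichlet quotient argument.

Let $L(t)$ be the length of the curve over $x$. Use the coordinate $\sigma=2\pi s/L(t)\in\mathbb R/2\pi\mathbb Z$, with $s$ measured from a fixed point of $Y_x$. Write $W(\sigma,t)$ for $w$ in this coordinate. Primes denote $\sigma$-derivatives, and norms are those of $L^2(d\sigma)$.

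By (9) and Proposition 4,
$$W_t=\rho(t)W''+W+G,$$
where $\rho=(2\pi/L)^2=1+O(e^{-t})$ and $G=k^2W-\sigma_tW'$. In particular
$$\|G\|\le Ce^{-t}(\|W\|+\|W'\|).$$

By Lemma 7, $W(t)\neq0$ for finite $t$. Put $q=\|W'\|^2/\|W\|^2$ and $Z=W''+qW$. Then $Z\perp W$, and
$$\dot q=-\frac{2\langle Z,W_t\rangle}{\|W\|^2}
=-\frac{2\rho\|Z\|^2+2\langle Z,G\rangle}{\|W\|^2}
\le\frac{\|G\|^2}{2\rho\|W\|^2}\le Ce^{-2t}(1+q).$$
So $q$ is bounded by some constant $q_*$.

Let $\mathcal K$ be the set of functions $U\in H^1$ such that

* $\|U\|=1$, $\|U'\|^2\le q_*$ and $\int U=0$;
* $U\ge0$ on some closed arc and $U\le0$ on its complement.

This set is compact in $C^0$, and it contains $W(t)/\|W(t)\|$ for all finite $t$.

Let $p_E$ be the orthogonal projection onto $E=\operatorname{span}(\cos,\sin)$. We claim that $p_EU\ne0$ for $U\in\mathcal K$. Since $U$ changes sign, its arc is neither a point nor the whole circle. So some function $\cos(\sigma-\sigma_0)-\epsilon$ is positive inside the arc and negative outside it. Its integral against $U$ is positive. Since $\int U=0$, the claim follows.

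By compactness, $\|W\|\le C\|p_EW\|$ for all finite $t$. Therefore
$$\Big\|\frac d{dt}p_EW\Big\|=\|(1-\rho)p_EW+p_EG\|\le Ce^{-t}\|p_EW\| .$$
Thus $\log\|p_EW\|$ is bounded below, which proves the lemma. ∎

At $t=\infty$ the curves are great circles. So $n$ is constant on each fibre, and defines a smooth map $p:M\to\mathbb S$. Since $\theta\to0$,
$$\alpha_\infty=-\langle dT,n\rangle=\langle T,dn\rangle,\qquad h(\cdot,\infty)=\langle T,dp(v)\rangle .$$
By Lemma 8, $dp(v)\ne0$ for every $v\ne0$. So $p$ is a local diffeomorphism of spheres, and hence a diffeomorphism.

On $Y_x$, the vector $T$ runs once, with nonzero speed, around the unit circle of $p(x)^\perp$. Hence $\alpha_\infty$ satisfies (a) and (b), and
$$\max h(\cdot,\infty)=|dp(v)|. \tag{10}$$

### 4.4 The metrics are Zoll

For $t\in[0,\infty]$, let $F_t$ be the Finsler metric obtained from $\alpha_t$ by Lemma 1.

**Proposition 9.** *We have $F_t\in\mathcal Z$ for all $t\in[0,\infty]$. Moreover $F_0=F+d\psi$ and $F_\infty\in\mathcal R$.*

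*Proof.* The last two claims follow from (8) and (10).

Since $\alpha_t$ is a contact form, $c_t^*\omega=d\alpha_t$ vanishes nowhere. So $c_t:Y\to\mathbb S$ is a submersion, and the Reeb field spans $\ker dc_t$. As $Y$ is compact and connected and $\mathbb S$ is simply connected, $c_t$ is a fibre bundle with connected fibres. The Reeb orbits are therefore exactly the circles $c_t^{-1}(y)$.

Each such circle meets each $Y_x$ at most once, because $c_t|_{Y_x}$ is injective. So all geodesics of $F_t$ are simple and closed.

The length of the geodesic labelled by $y$ is
$$\oint_{c_t^{-1}(y)}\alpha_t=-\oint_{c_t^{-1}(y)}\beta .$$
Along this circle, $T$ is a loop of unit vectors in the fixed plane $y^\perp$, and $\beta$ is the differential of its angle. So the length lies in $2\pi\mathbb Z$. It is continuous in $(y,t)\in\mathbb S\times[0,\infty]$, and by (8) it equals $2\pi$ at $t=0$. Hence it always equals $2\pi$. ∎

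## 5. Proofs of Theorem A and the Corollary

**Proof of Theorem A.** For $0\le\lambda\le1$, the function
$$F+\lambda\,d\psi=(1-\lambda)F+\lambda F_0$$
is a Finsler metric. It has the same oriented geodesics as $F$, with the same lengths, so it lies in $\mathcal Z$.

Define $R_\tau(F)$ by following this segment for $\tau\in[0,\frac12]$, and then following $F_t$, $0\le t\le\infty$, for $\tau\in[\frac12,1]$. Use fixed smooth reparametrizations that are constant near $\tau=\frac12$, with $t=1/(1-\tau)$ near $\tau=1$. The exponential convergence of all derivatives makes the path smooth at $\tau=1$.

*Independence of choices.* The form $\beta$ is unchanged if $c$ is composed with a rotation, or if the orientation of the fibres is reversed. The function $\theta$ is the unique bounded function for which $d\theta-\beta$ satisfies the last two equations of (7). So $\alpha_t$ depends only on $F$ and $t$.

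*Continuity.* This follows from Propositions 3 and 4 and Lemmas 5 and 1.

*Equivariance.* Equivariance under diffeomorphisms follows from (1). Replacing $c$ by $-c$ changes the signs of $\beta$, $\theta$ and $\alpha$. By (1), the form attached to $\check F$ at time $t$ is therefore $-\iota^*\alpha_t$. Its Finsler metric is the reverse of $F_t$. So $R_\tau$ commutes with reversal.

*Round metrics are fixed.* If $F\in\mathcal R$, then $R_\tau(F)$ is invariant under the isometry group of $F$, which is transitive on $Y$. So $R_\tau(F)$ is a constant multiple of $F$. The length normalization makes the constant $1$. ∎

**Proof of the Corollary.** Rescaling reduces each statement to a fixed length of geodesics.

Let a compact Lie group $K$, possibly trivial, act smoothly on $M$. By Theorem A, the fixed set $\mathcal Z^K$ and its reversible part both deformation retract onto $\mathcal R^K$. By Lemma 2, the map
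$$g\mapsto r\big(g,\ 4\pi\,dA_g/\operatorname{Area}(g)\big)$$
retracts the nonempty convex set of $K$-invariant Riemannian metrics onto $\mathcal R^K$. So $\mathcal R^K$ is contractible. Also, $R_\tau$ descends to the quotient by $\operatorname{Diff}(M)$, in which $\mathcal R$ is a single point. This proves statements 1 and 2.

For statement 3, let $a$ be the deck transformation of $M\to\mathbb{RP}^2$. By statement 2, it suffices to identify the Zoll metrics on $\mathbb{RP}^2$ of length $\pi$ with the $a$-invariant elements of $\mathcal Z$.

For a Zoll metric on $\mathbb{RP}^2$, the space of oriented geodesics is an oriented closed surface with finite fundamental group, hence a sphere. So an orbit of the geodesic flow generates the fundamental group of the ray bundle, and the geodesics are noncontractible. They therefore lift to simple closed geodesics of twice the length.

Conversely, let $F\in\mathcal Z$ be $a$-invariant. By (1), there is a rotation $O$ with $c_t\circ a_*=O\circ c_t$ at $t=0$, and hence for all $t\in[0,\infty]$. The map $a$ is a fixed-point-free isometric involution of the round metric $F_\infty$. So it is the antipodal map of that metric, and preserves each of its oriented geodesics. Thus $O$ is the identity.

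It follows that $a$ preserves each oriented geodesic of $F$, and so acts on it as the shift by $\pi$. The quotient metric is therefore Zoll, with geodesics of length $\pi$. ∎

## 6. Riemannian deformations

### 6.1 The construction of LeBrun and Mason

Let $Q\subset\mathbb{CP}^2$ be the conic $z_1^2+z_2^2+z_3^2=0$. A closed connected embedded surface $P\subset\mathbb{CP}^2\setminus Q$ is *docile* if it is totally real and transverse to every tangent line of $Q$. It is *Lagrangian* if $\operatorname{Im}\Upsilon$ vanishes on it, where
$$\Upsilon=\pm\frac{z_1\,dz_2\wedge dz_3+z_2\,dz_3\wedge dz_1+z_3\,dz_1\wedge dz_2}{(z_1^2+z_2^2+z_3^2)^{3/2}} .$$

Identify $\mathbb S$ with $\mathbb{CP}^1$ by stereographic projection. The map
$$\Pi(z,w)=[\,i(zw+1):zw-1:z+w\,]$$
is a double cover $\mathbb S\times\mathbb S\to\mathbb{CP}^2$ branched over $Q$. We use the following results of [LM10] (Lemma 1 and its proof, Propositions 1–2, and Theorems 1–3).

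* The docile surfaces are exactly the surfaces $\Pi(\operatorname{graph}\varphi)$, where $\varphi$ is a smooth fixed-point-free involution of $\mathbb S$.
* If $P$ is docile, each point of $Q$ lies on a unique holomorphic disk with boundary on $P$ that generates $H_2(\mathbb{CP}^2,P)$. This disk is embedded, meets $Q$ once and transversally, and has normal Maslov index $1$.
* These disks define a Zoll projective structure on $Q$. A geodesic consists of the disks whose boundaries pass through a given point of $P$.
* If $P$ is Lagrangian, this structure comes from a Zoll Riemannian metric in the conformal class of $Q$, unique up to scale. The antipodal involution gives a round metric.

### 6.2 The Lagrangian condition is optimal transport

Consider the reflector antenna cost $\kappa(x,y)=-\log|x-y|$ on $\mathbb S$. In stereographic coordinates it equals $-\log|z-w|$, up to a function of $z$ and a function of $w$. It follows that $y\mapsto d_x\kappa(x,y)$ is a diffeomorphism from $\mathbb S\setminus\{x\}$ onto $T_x^*\mathbb S$.

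Direct computation gives
$$\Pi^*\Upsilon=\pm2i\,\frac{dz\wedge dw}{(z-w)^2},\qquad d(d_x\kappa)=\operatorname{Re}\frac{dz\wedge dw}{(z-w)^2}.$$
So $\Pi(\operatorname{graph}\varphi)$ is Lagrangian if and only if there is a function $u$ on $\mathbb S$ with
$$du(x)+d_x\kappa(x,\varphi(x))=0. \tag{11}$$

We use the following theorem of Loeper [Lo, Theorems 2.4 and 2.5], which builds on work of X.-J. Wang, Guan–Wang and Ma–Trudinger–Wang.

> For two smooth positive densities of equal mass on $\mathbb S$, the optimal transport plan for $\kappa$ is unique. It is the graph of a map $\varphi$ satisfying (11) with $u\in C^\infty(\mathbb S)$.

Let $\varphi_\mu$ denote the optimal map from a smooth positive density $\mu$ to itself.

**Proposition 10.** *The Lagrangian docile surfaces are exactly the surfaces $\Pi(\operatorname{graph}\varphi_\mu)$. If $\Pi(\operatorname{graph}\varphi)$ is such a surface and $\varphi$ preserves $\mu$, then $\varphi=\varphi_\mu$. The map $\mu\mapsto\varphi_\mu$ is continuous, and takes smooth paths to smooth paths.*

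*Proof.* The map $\varphi_\mu$ is smooth, has no fixed points, and satisfies (11). Since $\kappa$ is symmetric, the transpose of the optimal plan is also optimal. By uniqueness, $\varphi_\mu$ is an involution. So it defines a Lagrangian docile surface.

Conversely, let $\varphi$ be any fixed-point-free $C^1$ diffeomorphism satisfying (11). For fixed $y$, the function $x\mapsto u(x)+\kappa(x,y)$ tends to $+\infty$ as $x\to y$. By (11) and the injectivity of $d_x\kappa(x,\cdot)$, its only critical point is $x=\varphi^{-1}(y)$. That point is therefore its unique minimum.

Writing $u^*(y)$ for the minimum value, we obtain
$$\kappa(x,y)\ge u^*(y)-u(x),$$
with equality exactly on the graph of $\varphi$. Integrating this against transport plans shows that $\varphi=\varphi_\mu$ whenever $\varphi$ preserves $\mu$. An involution $\varphi$ preserves the density $\mu_0+\varphi^*\mu_0$, where $\mu_0=|\omega|$. This proves the first two assertions.

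For the last one, let $\varphi^u$ be the map determined by $u$ through (11), and consider the equation of densities
$$(\varphi^u)^*\mu-\mu=0 .$$
At the solution $\varphi^u=\varphi_\mu$, let $H(x)$ be the Hessian of $u+\kappa(\cdot,\varphi_\mu(x))$ at its minimum $x$. Then $H\ge0$. Differentiating (11) in $x$ gives $H=-\kappa_{xy}\,d\varphi_\mu$, which is invertible. So $H>0$.

Varying $u$ in (11) gives $(d\varphi_\mu)^{-1}\dot\varphi=H^{-1}d\dot u$. The linearization of the equation in $u$ is therefore
$$\dot u\mapsto\operatorname{div}_\mu(H^{-1}d\dot u)\,\mu .$$
For every $m$, this is an isomorphism from $C^{m+2,1/2}$ functions modulo constants onto $C^{m,1/2}$ densities of total mass zero.

The implicit function theorem gives solutions $u$ for nearby $\mu$, depending continuously on $\mu$ and smoothly along smooth paths. The corresponding maps $\varphi^u$ are diffeomorphisms preserving $\mu$, so they equal $\varphi_\mu$ by the argument above. Since $m$ is arbitrary, the assertion follows. ∎

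**Proof of Theorem B.** For a Lagrangian docile surface $P=\Pi(\operatorname{graph}\varphi)$, put
$$P_\tau=\Pi\big(\operatorname{graph}\varphi_{\mu_0+\tau\varphi^*\mu_0}\big),\qquad0\le\tau\le1 .$$
By Proposition 10, these surfaces are Lagrangian and docile. They depend continuously on $(P,\tau)$ and smoothly on $\tau$, and $P_1=P$.

The antipodal map preserves $\mu_0$ and satisfies (11) with $u=0$. So $P_0$ is the standard $\mathbb{RP}^2$ for every $P$. This proves contractibility.

It remains to check that the associated metrics $g_\tau$ vary smoothly. Each disk has doubled normal bundle $\mathcal O(1)$, so it is Fredholm regular by [Le, Theorems 3 and 4]. A nonzero real section of $\mathcal O(1)$ vanishes only on the real circle, so evaluation at the interior point where the disk meets $Q$ is an isomorphism. By the implicit function theorem and uniqueness, the disk through a point of $Q$ depends smoothly on that point and on $\tau$.

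Hence the projective structures on $Q$ vary smoothly. A projective class contains at most one Weyl connection for a given conformal structure, and that connection is determined by pointwise linear algebra. So the Levi-Civita connections of the $g_\tau$ vary smoothly. The same is then true of the parallel metrics $g_\tau$, normalized to have geodesics of length $2\pi$. Finally, $g_0$ is round. ∎

## References

[AB] J. C. Álvarez Paiva and G. Berck, *Finsler surfaces with prescribed geodesics*, preprint, 2010.

[ABHS] A. Abbondandolo, B. Bramham, U. Hryniewicz and P. Salomão, *A systolic inequality for geodesic flows on the two-sphere*, Math. Ann. 367 (2017).

[An] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988).

[Be] M. Berger, *A Panoramic View of Riemannian Geometry*, Springer, 2003.

[DE] A. Douady and C. Earle, *Conformally natural extension of homeomorphisms of the circle*, Acta Math. 157 (1986).

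[ES] C. Earle and A. Schatz, *Teichmüller theory for surfaces with boundary*, J. Differential Geom. 4 (1970).

[Ga] M. Gage, *Curve shortening on surfaces*, Ann. Sci. École Norm. Sup. 23 (1990).

[Gr] M. Grayson, *Shortening embedded curves*, Ann. of Math. 129 (1989).

[Gu] V. Guillemin, *The Radon transform on Zoll surfaces*, Adv. Math. 22 (1976).

[Hs] Y.-W. Hsu, *Curve shortening flow and smooth projective planes*, Comm. Anal. Geom. 27 (2019).

[Ja] D. Jane, *The Ricci flow does not preserve the set of Zoll metrics*, arXiv:0809.2722.

[Le] C. LeBrun, *Twistors, holomorphic disks, and Riemann surfaces with boundary*, arXiv, 2005.

[LM02] C. LeBrun and L. J. Mason, *Zoll manifolds and complex surfaces*, J. Differential Geom. 61 (2002).

[LM10] C. LeBrun and L. J. Mason, *Zoll metrics, branched covers, and holomorphic disks*, Comm. Anal. Geom. 18 (2010); arXiv:1002.2993.

[Lo] G. Loeper, *Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna*, Arch. Ration. Mech. Anal. 199 (2011); arXiv:1301.6229.

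[Sa] S. Sabourau, *Strong deformation retraction of the space of Zoll Finsler projective planes*, J. Symplectic Geom. 17 (2019); arXiv:1603.02129.
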